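# Planar self-avoiding walk in a random environment: criticality and superdiffusivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of $\mathbb Z^2$ independent bounded rewards with a common non-constant law, and weight each $n$-step self-avoiding walk from the origin by the exponential of its total reward. We prove that the walk is superdiffusive by a power. There is an absolute constant $\delta>0$ such that, however weak the disorder, the walk reaches distance $n^{1/2+\delta}$ with probability tending to one. The main step shows that, at the quenched critical point, crossing a distance $L$ costs a free energy $O(L^{1-\kappa})$ for an absolute $\kappa>0$. It also follows that the critical walk across a large square has polynomially small density.

## 1. Introduction

A *walk* is a finite oriented self-avoiding nearest-neighbour path in $\mathbb Z^2$. A single vertex counts as a *trivial* walk. Let the edges carry bounded i.i.d. real random variables $X_e$, with joint law $\mathbb P$. For $h\in\mathbb R$, a walk $\gamma$ and a family $\mathcal A$ of walks, set
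$$W_h(\gamma)=\exp\sum_{e\in\gamma}(X_e-h),\qquad Z_h(\mathcal A)=\sum_{\gamma\in\mathcal A}W_h(\gamma).$$
The *quenched self-avoiding walk* is the probability measure $P_n^X$ on $n$-step walks from the origin that is proportional to $W_h$. It does not depend on $h$. We write $\Lambda_R=[-R,R]^2\cap\mathbb Z^2$.

An $n$-step walk must reach a distance of order $\sqrt n$, simply because its vertices are distinct. Whether it typically goes polynomially further on $\mathbb Z^2$ is a long-standing problem even without disorder, where the predicted exponent is $3/4$. For that homogeneous walk, Madras [15] bounded the mean-square end-to-end distance below by $cn^{2/3}$, and there are sublinear upper bounds on the displacement [6, 1, 14]. A recent preprint [16] obtains the diameter exponent $3/4$ for the homogeneous walk on the honeycomb lattice.

The size of the walk in a quenched medium has been studied by physicists since [3]. Le Doussal and Machta [13] predicted that arbitrarily weak disorder is relevant in the plane, and suggested that it stretches the walk. The rigorous work concerns the partition function. Lacoin [12] proved that the quenched and annealed connective constants of the planar percolation cluster differ, and regarded the size of the disordered walk as out of reach. Chino and Sakai [5] showed that the quenched critical point of the present model is non-random. To our knowledge, the following is the first bound on the size of the walk that improves on the trivial exponent.

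**Theorem 1.1.** *There is an absolute constant $\delta>0$ with the following property. If $X_e$ is bounded and not almost surely constant, then for all large $n$, with $\mathbb P$-probability at least $1-n^{-\delta}$,*
$$P_n^X\Big(\max_{i\le n}\|\gamma_i\|_\infty\le n^{1/2+\delta}\Big)\le\exp(-n^{1/3}).$$

The walk here is unrestricted, and only the threshold for $n$ depends on the law of $X_e$.

The proof passes through the critical model. For $\mathbf e\in\{\pm\mathbf e_1,\pm\mathbf e_2\}$, a nontrivial walk $(\gamma_0,\dots,\gamma_n)$ is a *bridge* in direction $\mathbf e$ if $\gamma_0\cdot\mathbf e\le\gamma_i\cdot\mathbf e\le\gamma_n\cdot\mathbf e$ for all $i$. Its *span* is $(\gamma_n-\gamma_0)\cdot\mathbf e$. The bridge is *strict* if its span is positive and both inequalities are strict for $0<i<n$.

Let $h_c$ be the least $h$ such that $\mathbb E\log Z_h(\mathcal A)\le0$ for every finite non-empty family $\mathcal A$ of strict $\mathbf e_1$-bridges with the same two endpoints. Boundedness of $X_e$ makes $h_c$ finite. We will see that $h_c$ is the quenched free energy per step, and hence the critical point of [5].

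The *diamond* $D(0,L\mathbf e_1)$ is the family of walks from $0$ to $L\mathbf e_1$ whose other vertices $z$ satisfy $|z_2|<\min\{z_1,L-z_1\}$. We define $D(x,y)$ by symmetry whenever $x,y$ lie in a common row or column. Write $v_-=\max\{-v,0\}$.

**Theorem 1.2.** *There is an absolute constant $\kappa>0$ such that, for every bounded law of $X_e$, there is $A<\infty$ with*
$$\Big\|\big(\log Z_{h_c}(D(0,L\mathbf e_1))\big)_-\Big\|_{4}\le A\,L^{1-\kappa}\qquad\text{for all }L\ge1 .$$

Theorem 1.2 is used in the following way. A walk of length $n$ confined to $\Lambda_R$ has a free energy that varies by at least order $n/R$ from one box to another. If a better box can be reached at cost $R^{1-\kappa}$, then confinement is unfavourable once $n\gg R^{2-\kappa}$. This is the heuristic behind the exponent inequality $1/\zeta-\omega\le d/2$ of [13], where $\zeta$ is the size exponent and $\omega$ the energy exponent. Theorem 1.2 plays the role of the strict inequality $\omega<1$.

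Duminil-Copin, Kozma and Yadin [7] proved that the supercritical homogeneous walk in a domain is space-filling, and asked for a proof that the critical one is not. In a random environment we obtain a power bound on the critical density.

**Theorem 1.3.** *Let $X_e$ be bounded and non-constant. Sample a strict bridge from $(-R,0)$ to $(R,0)$ in $\Lambda_R$ with probability proportional to $W_{h_c}$. With $\mathbb P$-probability $1-O(R^{-\kappa/3})$, the chance that it has at least $R^{2-\kappa/4}$ steps is at most $\exp(-\sqrt R)$.*

**Organization.** Section 2 sets up notation and proves Theorem 1.2, by showing that a scale at which crossings are too expensive would make the model subcritical. Section 3 gives the fluctuation estimate and proves Theorem 1.3. Section 4 proves Theorem 1.1.

**Remark.** Theorem 1.1 concerns the maximal displacement rather than the end-to-end distance. It does not cover the homogeneous walk or hard obstacles, and our value of $\delta$ is very small.

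## 2. The cost of a critical crossing: proof of Theorem 1.2

From now on $h=h_c$ and we omit the subscript. Put $M=1+\operatorname{ess\,sup}|X_e-h_c|$. In this section $C$ denotes absolute constants. By the definition of $h_c$ and symmetry,
$$\mathbb E\log Z(\mathcal A)\le0 \tag{2.1}$$
for every finite family of strict bridges with a common direction and common endpoints.

Set
$$\chi(x,y)=(\log Z(D(x,y)))_-,\qquad T(\ell)=\|\chi(0,\ell\mathbf e_1)\|_4,\qquad \Psi(s)=\max_{\ell\le s}T(\ell).$$
A diamond contains the straight path, and consecutive collinear diamonds concatenate into a longer one. Hence
$$\chi(0,\ell\mathbf e_1)\le M\ell,\qquad T(\ell+\ell')\le T(\ell)+T(\ell').\tag{2.2}$$
Two diamonds that meet at a right angle share only the corner. So walks taken from a horizontal, a vertical and a further horizontal diamond, the first and last having the same direction, always concatenate to a walk.

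The first lemma is the splitting argument of van den Berg and Kesten [2], with a version for sums. Sharper inequalities are known for some integrable polymers [8].

**Lemma 2.1.** *Let $\mathcal T$ be a finite set of $k$-tuples $(\gamma^1,\dots,\gamma^k)$ of pairwise edge-disjoint walks. Let $W^1,\dots,W^k$ be the weights in $k$ independent copies of the environment. For any value of $h$:*

(i) *If $\varphi$ is concave, then $\mathbb E\varphi\big(\sum_{\mathcal T}\prod_jW(\gamma^j)\big)\le\mathbb E\varphi\big(\sum_{\mathcal T}\prod_jW^j(\gamma^j)\big)$.*

(ii) *Given thresholds $t_j(\gamma)$, the probability that some tuple has $W(\gamma^j)\ge t_j(\gamma^j)$ for all $j$ does not decrease when $W(\gamma^j)$ is replaced by $W^j(\gamma^j)$.*

**Proof:** Replace $X_e$ by its copies $X_e^j$ one edge at a time, conditioning on all other variables. A tuple uses $e$ at most once.

In (i), a sum $b_0+\sum_jb_je^{X_e}$ with $b_j\ge0$ becomes $b_0+\sum_jb_je^{X_e^j}$. The new sum is a convex combination of variables with the law of the old one, so Jensen's inequality applies.

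In (ii), an event $\bigcup_j\{X_e\in I_j\}$ becomes $\bigcup_j\{X^j_e\in I_j\}$. The $I_j$ are upper half-lines and so are nested. The first event has probability $\max_j\mathbb P(X_e\in I_j)$, and the second has at least that probability. $\square$

Next comes a finite-size criterion. It uses fractional moments, as does [12].

**Lemma 2.2.** *Let $\mathcal P$ be a translation-invariant family of nontrivial walks, each staying within sup-distance $s$ of its start. Suppose that every sufficiently long walk has an initial segment in $\mathcal P$. Let $\mathcal P_z$ consist of the members that start in $sz+[0,s)^2$. Then $\mathbb E Z(\mathcal P_0)^\theta\ge1/9$ for all $\theta\in(0,1]$.*

**Proof:** Otherwise $p=\mathbb EZ_h(\mathcal P_0)^\theta<1/9$ for some $h<h_c$, by continuity. Every walk from the origin consists of members of $\mathcal P_{z_0},\dots,\mathcal P_{z_{k-1}}$, with $z_0=0$ and $\|z_{i+1}-z_i\|_\infty\le1$, followed by a walk of bounded length. By subadditivity of $x^\theta$ and Lemma 2.1(i), the total $W_h$-weight of walks from the origin has $\theta$-th moment at most a constant times $\sum_k(9p)^k<\infty$.

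However, since $h<h_c$, some family of strict bridges with common endpoints has $\mathbb E\log Z_h>0$. Concatenate its translates. By the law of large numbers, the total weight is almost surely infinite. $\square$

**Definition 2.3.** An *$s$-block* of *length* $\ell\le10s$ is a family of strict bridges from $0$ to $\ell\mathbf e_1$ that lies in $\{|z_2|\le5s\}$ and contains $D(0,\ell\mathbf e_1)$, or an image of such a family under a lattice symmetry. Its *value* is $V=\log Z$ of the family.

Note that $\|V_-\|_4\le T(\ell)\le10\Psi(s)$. The next lemma adapts the argument by which Hammond [10] bounds the weight of critical greedy lattice animals: an object worth more than the cost of travelling to it would contradict criticality.

**Lemma 2.4.** *The value of an $s$-block satisfies $\mathbb P(V>t)\le C(\Psi(s)/t)^{4/3}$ for $t>0$.*

**Proof:** Fix $j\ge1$ and put $d=20js$. Place $j^2$ translates of the block, starting at the points of $20s\{0,\dots,j-1\}^2$. Their values $V_i$ are independent. If a translate runs from $x$ to $y$, extend it by diamonds along
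$$(-2d,0)\to(-d,0)\to(-d,x_2)\to x\qquad\text{and}\qquad y\to(2d,y_2)\to(2d,0)\to(3d,0).$$
All the resulting walks are strict bridges from $(-2d,0)$ to $(3d,0)$.

At most $6j^2$ diamonds are used, and each has $\|\chi\|_4\le40j\Psi(s)$ by (2.2). So the largest $\chi$ has mean at most $Cj^{3/2}\Psi(s)$. Applying (2.1) to the union of these families gives $\mathbb E\max_iV_i\le Cj^{3/2}\Psi(s)$. The same bound holds for $\mathbb E(\max_iV_i)_+$, because $\mathbb E(V_1)_-\le10\Psi(s)$. Markov's inequality and independence now give $\mathbb P(V>2Cj^{3/2}\Psi(s))\le j^{-2}$. $\square$

Let $Q_s=[0,s]^2\cap\mathbb Z^2$, and let $G_s$ be the logarithm of the total weight of all walks in $Q_s$. Let $g(s)$ be the least $t\ge M+5$ with $\mathbb P(G_s>t)\le1/20$. The trivial walks show that $|Q_s|\le e^{g(s)}$. Counting walks shows that $g(s)\le CMs^2$.

**Lemma 2.5.** *For integers $k\ge1$, $\mathbb P(G_s\ge3kg(s))\le5^{-k}$. In particular $\mathbb E e^{G_s/(3g(s))}\le6$.*

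**Proof:** Write $g=g(s)$. For a walk $\pi$ in $Q_s$, let $Z^\pi$ be the total weight of its continuations. These are the walks $\gamma$, including the trivial one, for which the concatenation $\pi\gamma$ is a walk in $Q_s$.

Suppose that $Z^\pi\ge e^{2jg}$ with $j\ge1$. Let $\mathcal G$ be the set of continuations $\gamma$ with $Z^{\pi\gamma}\ge e^{2(j-1)g}$. Cutting each continuation after its longest initial segment in $\mathcal G$ gives
$$e^{2jg}\le Z^\pi\le Z(\mathcal G)\,(1+4e^M)\,e^{2(j-1)g}.$$
Since $g\ge M+5$, we get $Z(\mathcal G)\ge e^{g+3}$.

Give each walk $\gamma$ in $Q_s$ independent mean-one exponential marks $E^1_\gamma,\dots,E^k_\gamma$. Call $\gamma$ *$j$-open* if $W(\gamma)\ge e^{g+3}E_\gamma^j$. Given the environment, a family $\mathcal G$ has a $j$-open member with probability $1-\exp(-e^{-g-3}Z(\mathcal G))$. For the family above, this is at least $1/2$.

If $G_s\ge3kg$, then some trivial $\pi$ has $Z^\pi\ge e^{2kg}$. Extend it successively by a $j$-open member of $\mathcal G$, for $j=k,\dots,1$. With conditional probability at least $2^{-k}$, we obtain edge-disjoint walks $\gamma^1,\dots,\gamma^k$ such that $\gamma^j$ is $j$-open.

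On the other hand, a $1$-open walk exists in $Q_s$ with probability at most $1/20+e^{-3}<1/10$. By Lemma 2.1(ii), applied conditionally on the marks, such a $k$-tuple exists with probability at most $10^{-k}$. This gives the first claim. The second follows from $\sum_{k\ge0}e^{k+1}5^{-k}<6$. $\square$

Let $K\ge16$ be a power of two, to be fixed in the next lemma. For the rest of this section, the scales $s$ are powers of $K$. For $s\ge K^2$ put $\sigma=s/(2K)$. Let $\mathcal B_s$ be the family of bridges in $Q_s$, in any direction, with span at least $\sigma$. Let $\Xi_s$ be the sum of $\prod_{\gamma\in S}W(\gamma)$ over all sets $S$ of pairwise edge-disjoint members of $\mathcal B_s$.

**Lemma 2.6.** *For a suitable absolute $K$, if $x\ge0$ and $\mathbb P(\log\Xi_s>x)\le1/25$, then*
$$g(s)\le x+\sqrt K\,g(s/K).$$

**Proof:** We use the Hammersley–Welsh decomposition [9], stopped at width $\sigma$. If a walk has horizontal extent at least $\sigma$, remove a segment joining a leftmost vertex to a rightmost one. This segment is in $\mathcal B_s$. Each of the two remaining pieces has an endpoint in one of its own extreme columns. From that endpoint, remove the segment reaching the opposite extreme column of the piece, and repeat while the horizontal extent is at least $\sigma$. At most two pieces remain.

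Treat each of them in the same way in the vertical direction. The walk is then cut into members of $\mathcal B_s$ and at most four pieces whose extents in both directions are less than $\sigma$. The pieces determine the walk.

Each small piece lies in one of the squares $\sigma z+Q_{s/K}$, $z\in\{0,\dots,2K\}^2$. Let $G^*$ be the largest of the corresponding copies of $G_{s/K}$. Then
$$G_s\le\log\Xi_s+8\log(2K+1)+4G^*.$$
By Lemma 2.5, $G^*\le C(\log K)\,g(s/K)$ with probability at least $99/100$. Take $K$ large. $\square$

We now assume that Theorem 1.2 fails for some $\kappa\le1/2000$ and $A\ge M$, to be chosen at the end. Let $L$ be the least integer with $T(L)>AL^{1-\kappa}$. By (2.2), $L\ge A/M$. Define
$$\tau=T(L)/L,\qquad\lambda(s)=(L/s)^\kappa,\qquad\Phi(s)=\lambda(s)\,\tau s .$$
For every integer $\ell\le L$, minimality gives
$$\Psi(\ell)\le\Phi(\ell),\qquad \Phi(\ell)\ge A\ell^{1-\kappa}\ge M\ell^{3/4}.\tag{2.3}$$
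Thus travel at scale $s$ costs at most $\lambda(s)\tau$ per unit distance. The next lemma says that, on average, no block does much better than $\tau$.

**Lemma 2.7.** *If $s\le L/100$ and $t\ge0$, then an $s$-block of length $\ell$ satisfies*
$$\mathbb E\min\{V,t\}\le-\tau\ell+C(\Phi(s)+t)\sqrt{s/L}.$$

**Proof:** Let $k=\lfloor(L-12s)/\ell\rfloor\ge L/(20s)$. Concatenate a diamond of length $6s$, then $k$ translates of the block, and then a diamond of length between $6s$ and $16s$ ending at $L\mathbf e_1$. The resulting walks lie in $D(0,L\mathbf e_1)$.

The truncated values $V_i'=\min\{V_i,t\}$ are i.i.d. They have $\|V_i'\|_4\le t+10\Phi(s)$, and their mean is non-positive by (2.1). The fourth-moment bound for independent sums gives
$$\tau L=T(L)\le22\Phi(s)+k\,|\mathbb EV_1'|+C\sqrt k\,(t+\Phi(s)).$$
Divide by $k$ and use $L/k\ge\ell$. $\square$

**Lemma 2.8.** *Let $K^2\le s\le L$, and let $u\le s$ be a power of two. The family $\mathcal B_s$ is a union of $N\le C(s/u)^4$ non-empty classes, and there is a random variable $U\ge0$ with $\mathbb EU\le C\Phi(s)(u/s)^{1/4}$, such that the following holds.*

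*For each class $\mathcal C$, with $Y=\log Z(\mathcal C)$, there are a random variable $Y'$, a copy $(\tilde Y,\tilde Y',\tilde U)$ of $(Y,Y',U)$, and an $s$-block of length at least $2\sigma$ and value $V$, for which*
$$Y\le Y'+U,\qquad Y'+\tilde Y'\le V,$$
*and $(Y,Y')$ is independent of $(\tilde Y,\tilde Y')$.*

**Proof:** We treat the direction $\mathbf e_1$. The other directions are handled by rotating $Q_s$, and we add the four variables $U$.

Write $u=2^k$. For $p\in Q_s$ and $0\le j\le k$, let $p^{(j)}=2^j\lfloor p/2^j\rfloor-2^{j+1}\mathbf e_1$, where the rounding is coordinatewise. We can go from $p^{(j)}$ to $p^{(j-1)}$ along edges of the lattice $2^{j-1}\mathbb Z^2$: one edge to the right, at most one up, and then one or two to the right. Two unit edges lead from $p^{(0)}$ to $p$.

Placing a diamond on each of these edges gives a family of strict bridges from the *hub* $p^{(k)}$ to $p$. The mirror-image construction, in the vertical axis of $Q_s$, gives a family of strict bridges from $p$ to an exit hub on its right. Each route uses at most six edges of each lattice $2^j\mathbb Z^2$, and these edges lie in $[-2s,3s]\times[0,s]$.

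Let $\chi_j$ be the largest value of $\chi$ over the edges of $2^j\mathbb Z^2$ in that rectangle, and put
$$U=4\log(s+1)+12\sum_{j\le k}\chi_j .$$
By (2.3),
$$\mathbb E\chi_j\le C(s/2^j)^{1/2}\Phi(2^j)\le C\Phi(s)(2^j/s)^{1/4}.$$
Also $\log(s+1)\le C\Phi(s)s^{-1/4}$. This proves the bound on $\mathbb EU$.

A class consists of the $\mathbf e_1$-bridges in $\mathcal B_s$ whose start has a given hub $x$ and whose end has a given exit hub $y$. Attach the two routes to each bridge of the class. We obtain a family $\mathcal C'$ of strict bridges from $x$ to $y$. Put $Y'=\log Z(\mathcal C')$. There are at most $(s+1)^4$ pairs of endpoints, and retaining the best pair gives $Y\le Y'+U$.

Define the copy by reflecting the environment in the column of $y$. The stated independence holds because the two pairs depend on edges on opposite sides of that column. Let $\ell=2(y_1-x_1)$, so that $2\sigma\le\ell\le10s$. The block consists of $D(x,x+\ell\mathbf e_1)$ together with all concatenations of a member of $\mathcal C'$ and a reversed member of its mirror image. $\square$

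The sum $\Xi_s$ allows very many bridges, as happens when a walk spirals. We control it by comparison with random walks of negative drift.

**Lemma 2.9.** *There are absolute constants $C_*,\varepsilon_*>0$ such that*
$$g(s)\le2\,(C_*\lambda(s))^{300}\,\Phi(s)\qquad\text{whenever }K\le s\le\varepsilon_*L.$$

**Proof:** Write $\Phi=\Phi(s)$, $\Gamma=C_*\lambda(s)$ and $a=\tau\sigma$. We take $C_*$ larger than $2K$ and large compared with the constants $C$ below, none of which depends on it. Then $a\ge\Phi/\Gamma$. Since $\kappa\le1/2000$, we may choose $\varepsilon_*\le1/100$ so that $\sqrt{s/L}\le\Gamma^{-112}$.

If $s\le\Gamma^8$, then $g(s)\le CMs^2\le\Gamma^{17}\Phi$, and we are done. Otherwise we claim that
$$\mathbb P(\log\Xi_s>\Gamma^{300}\Phi)\le1/25.\tag{2.4}$$
The lemma follows from (2.4) by induction on the scale. Indeed, Lemma 2.6 then gives $g(s)\le(1+2K^{-1/2+301\kappa})\Gamma^{300}\Phi\le2\Gamma^{300}\Phi$.

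To prove (2.4), apply Lemma 2.8 with $\Gamma^{-8}s/2<u\le\Gamma^{-8}s$. Then $N\le\Gamma^{33}$ and $\mathbb EU\le a/4$. Fix a class, and put
$$t=\Gamma^{110}\Phi,\qquad\xi=\min\{V,t\}+U+\tilde U.$$
The block has $\tau\ell\ge2a$, so Lemma 2.7 gives $\mathbb E\xi\le-2a+a/2+a/2=-a$. The estimates on $\chi_j$ in Lemma 2.8 hold in $L^4$, so $\operatorname{Var}\xi\le Ct^2$. Moreover,
$$Y+\tilde Y\le(\xi+a/2)+\big((V-t)_+-a/2\big).\tag{2.5}$$

Consider the partial sums of i.i.d. copies of the two terms on the right of (2.5).

For the first term we use Kingman's inequality [11]: a random walk whose increments have mean $-b<0$ and variance $v$ has expected supremum at most $v/(2b)$. Here that is at most $Ct^2/a\le\Gamma^{222}\Phi$. So the supremum exceeds $\Gamma^{257}\Phi$ with probability at most $\Gamma^{-35}$.

For the second term, Lemma 2.4 gives $\mathbb E(V-t)_+\le C\Gamma^{-110/3}\Phi$. By the maximal inequality for averages, the partial sums ever become positive with probability at most $2\mathbb E(V-t)_+/a\le\Gamma^{-35}$.

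Finally, a single term satisfies
$$\mathbb P(Y>2t)\le\mathbb P(V>2t)^{1/2}+\mathbb P(U>t)\le\Gamma^{-35}.$$

Let $\Sigma_k^{\mathcal C}$ be the partial sums of i.i.d. copies of $Y$. Group the terms in pairs, first setting aside the initial term when $k$ is odd. The three estimates give
$$\mathbb P\Big(\sup_k\Sigma^{\mathcal C}_k>\Gamma^{258}\Phi\Big)\le5\Gamma^{-35}.$$

A set counted by $\Xi_s$ has at most $4s^2$ members. List it class by class, padding with trivial walks, and give each position in the list its own environment. The resulting sum is at most
$$\Xi^*=\prod_{\mathcal C}\sum_{k=0}^{4s^2}e^{\Sigma_k^{\mathcal C}}.$$
We have $\log\Xi^*\le\Gamma^{292}\Phi$ with probability at least $1-5\Gamma^{-2}$. Lemma 2.1(i), with $\varphi(z)=\min\{1,z\exp(-\Gamma^{300}\Phi)\}$, now gives (2.4). $\square$

When $\lambda(s)$ is close to one, much more is true.

**Lemma 2.10.** *For every $\eta>0$ there is $\varepsilon\in(0,1)$, depending only on $\eta$, such that if $1/\varepsilon\le s\le\varepsilon L$ and $K^\kappa\lambda(s)\le1+\varepsilon$, then*
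$$\mathbb P\big(Z(\mathcal B_s)>e^{-\tau s/(16K)}\big)\le\eta .$$

**Proof:** Let $a=\tau\sigma\ge\Phi(s)/(4K)$. In Lemma 2.8, fix $u/s$, depending only on $\eta$, so that $\mathbb P(U>a/4)\le\eta/2$. Then $N$ is bounded in terms of $\eta$.

The block of any class has length $\ell\ge s/K$. By (2.3), and by Lemma 2.7 with $t=0$,
$$\|V_-\|_2\le\Phi(\ell)\le(1+\varepsilon)\tau\ell,\qquad \mathbb EV_-\ge(1-C\sqrt\varepsilon)\tau\ell .$$
Chebyshev's inequality gives $\mathbb P(V\ge-\tau\ell/2)\le C\sqrt\varepsilon$. Since $a\le\tau\ell/2$, it follows that $\mathbb P(Y'\ge-a/2)\le C\varepsilon^{1/4}$.

For small $\varepsilon$, therefore, every class has $Y\le-a/4$ with probability at least $1-\eta$. On this event $Z(\mathcal B_s)\le Ne^{-a/4}\le e^{-a/8}$, because $a$ is large by (2.3). $\square$

**Proof of Theorem 1.2:** Let $\eta=1/(960K)$. Take $\varepsilon$ from Lemma 2.10 and put $\varepsilon'=\min\{\varepsilon,\varepsilon_*\}$. Choose an integer $I$ with $4(2C_*)^{300}K^{-I/2}\le\eta/2$. Then choose $\kappa\le1/2000$ with $(K^{I+2}/\varepsilon')^\kappa\le1+\varepsilon$. All these constants are absolute.

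Let $s$ be the largest power of $K$ not exceeding $\varepsilon'L$. By taking $A$ large we make $L$, $s$ and $\tau s$ as large as we wish. Lemma 2.10 then applies at each scale $sK^{-i}$ with $0\le i\le I$.

Since $\log\Xi_{s'}\le Z(\mathcal B_{s'})$, Lemma 2.6 applies with $x=1$ at each such scale $s'$. Iterating it, and using Lemma 2.9 at the smallest scale, we obtain
$$g(s)\le IK^{I/2}+K^{I/2}\cdot4(2C_*)^{300}\,\tau sK^{-I}\le\eta\,\tau s .$$
Put $\theta=80K/(\tau s)$. Then $4\theta\le1/(3g(s))$, so $\theta\le1$ and $\mathbb Ee^{4\theta G_s}\le6$ by Lemma 2.5.

Let $\mathcal P$ consist of the walks that end on first reaching sup-distance $s/4$ from their start. Those that start in $[0,s/4)^2$ lie in a fixed translate of $Q_s$. Each is a walk followed by a bridge of span $s/4\ge\sigma$. After translating,
$$Z(\mathcal P_0)\le e^{G_s}Z(\mathcal B_s)\le e^{2G_s}.$$
Use the first bound when $Z(\mathcal B_s)\le e^{-\tau s/(16K)}$. Otherwise use the second bound and the Cauchy–Schwarz inequality. This gives
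$$\mathbb EZ(\mathcal P_0)^\theta\le6e^{-5}+\sqrt{6\eta}<1/9,$$
which contradicts Lemma 2.2. $\square$

## 3. The density of the critical walk: proof of Theorem 1.3

From now on $X_e$ is non-constant, and the constants $c,C>0$ may depend on its law. The next lemma is a finite-size Harris estimate in the manner of Chayes, Chayes, Fisher and Spencer [4]. A similar change of measure is applied to self-avoiding walk in [12].

**Lemma 3.1.** *Let $\mathcal A$ be a family of walks in $\Lambda_R$, each with at least $m$ steps, and let $F=\log Z(\mathcal A)$. For every real $x$,*
$$\mathbb P(F\ge x+cm/R)\ge c\,\big(\mathbb P(F\ge x)-2e^{-cm/R}\big)_+^2 .$$

**Proof:** Independently for each edge of $\Lambda_R$, with probability $1/R$, replace $X_e$ by the maximum of $X_e$ and a fresh copy. Call the new environment $X^+$, and its weights $W^+$ and $Z^+$.

The law of $X_e^+$ has density $1+f/R$ with respect to that of $X_e$, where $|f|\le1$ and $\mathbb Ef=0$. There are at most $12R^2$ edges, so the joint density has second moment at most $e^{12}$. Thus, for any event $E$,
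$$\mathbb P(X\in E)\ge e^{-12}\,\mathbb P(X^+\in E)^2 .\tag{3.1}$$

Choose $a<b$ with $\mathbb P(X_e\le a)>0$ and $\mathbb P(X_e\ge b)>0$, and let $v=(a+b)/2$. We always have $X_e\le X_e^+$. On $\{X_e<v\}$, the conditional probability given $X_e$ that $X^+_e\ge b$ is at least $c/R$. On $\{X_e^+\ge v\}$, the conditional probability given $X_e^+$ that $X_e\le a$ is at least $c/R$. In both cases the conditional expectation of $e^{X_e-X_e^+}$ is at most $1-c/R$.

Let $\mathcal A_1$ consist of the walks in $\mathcal A$ having at least $m/2$ edges with $X_e<v$, and let $\mathcal A_2=\mathcal A\setminus\mathcal A_1$. By the Cauchy–Schwarz inequality,
$$\frac{Z(\mathcal A_1)}{Z^+(\mathcal A)}\le\sum_{\gamma\in\mathcal A_1}\frac{W(\gamma)}{Z(\mathcal A_1)}\cdot\frac{W(\gamma)}{W^+(\gamma)} .$$
Given $X$, the right side has mean at most $e^{-cm/R}$.

Every walk in $\mathcal A_2$ has at least $m/2$ edges with $X_e^+\ge v$. So, given $X^+$, the ratio $Z(\mathcal A_2)/Z^+(\mathcal A)$ also has mean at most $e^{-cm/R}$.

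By Markov's inequality, after decreasing $c$, we have $\log Z^+(\mathcal A)\ge F+cm/R$ with probability at least $1-2e^{-cm/R}$. Now apply (3.1). $\square$

**Proof of Theorem 1.3:** The bridges in the theorem form an $R$-block. Let $V$ be its value and put $t=R^{1-\kappa/2}$. Theorem 1.2 and Lemma 2.4 give
$$\mathbb P(V<-t)\le CR^{-2\kappa},\qquad\mathbb P(V>t)\le CR^{-2\kappa/3}.$$
Let $F\le V$ be the logarithm of the weight of the bridges with at least $m=\lceil R^{2-\kappa/4}\rceil$ steps. For large $R$ we have $cm/R>3t$. So Lemma 3.1, with $x=-2t$, gives $\mathbb P(F\ge-2t)\le CR^{-\kappa/3}$. Hence $e^{F-V}\le e^{-t}\le e^{-\sqrt R}$ with the required probability. $\square$

## 4. Superdiffusivity: proof of Theorem 1.1

We cut a confined walk at a rightmost vertex and replace its second part by a walk in a better box nearby. The difficulty is that the length $m$ of the second part depends on the environment. We can afford to inspect only a small power of $R$ boxes, which rules out a union bound over $m$. We therefore first show that the free energy of the second part is almost non-increasing in $m$, so that few values of $m$ matter.

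An event holds *with overwhelming probability* if its complement has probability $o(R^{-j})$ for every $j$. We use Talagrand's inequality [17]: a convex $b$-Lipschitz function $F$ of independent variables bounded by $M$ satisfies $\mathbb P(|F-\mathbb EF|>t)\le Ce^{-ct^2/b^2}$. For a finite non-empty family of walks with at most $m$ steps, $F=\log Z$ is convex and $\sqrt m$-Lipschitz. Therefore
$$\mathbb P(|F-\mathbb EF|>t)\le Ce^{-ct^2/m}.\tag{4.1}$$

Let $Z_n$ be the total weight of the $n$-step walks from the origin.

**Lemma 4.1.** $\mathbb P(\log Z_n<-\sqrt n\log n)\le Ce^{-c\log^2n}$.

**Proof:** Lemma 2.2, applied to the $n$-step walks with $s=n$, gives $n^2\,\mathbb EZ_n^\theta\ge1/9$. By (4.1),
$$\mathbb EZ_n^\theta\le C\exp(\theta\,\mathbb E\log Z_n+C\theta^2n).$$
Taking $\theta=\sqrt{(\log n)/n}$ gives $\mathbb E\log Z_n\ge-C\sqrt{n\log n}$. Apply (4.1) again. $\square$

Let $x,y$ lie in a common row or column, at distance $d$. The *$r$-corridor* from $x$ to $y$ is the family obtained by concatenating $\lfloor d/r\rfloor$ diamonds of length $r$ and a straight path. Its walks have at most $(d+1)r$ steps and stay within $r/2$ of the segment $[x,y]$.

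**Lemma 4.2.** *Fix $\rho\in(0,1)$ and let $r=\lceil R^\rho\rceil$. With overwhelming probability, every $r$-corridor of length $d$ with endpoints in $\Lambda_{R^2}$ satisfies*
$$\log Z\ge-2Ar^{-\kappa}d-2r^2.$$

**Proof:** The costs $\chi$ of the diamonds are independent and lie in $[0,Mr]$. By Theorem 1.2 they have mean at most $Ar^{1-\kappa}$. Since $\mathbb Ee^{\chi/(Mr)}\le e^{2\mathbb E\chi/(Mr)}$, their sum exceeds $2Ar^{-\kappa}d+r^2$ with probability at most $e^{-r/M}$. The straight path costs at most $Mr\le r^2$. Take a union bound over the endpoints. $\square$

Set
$$\alpha=\kappa/100,\qquad\beta=\alpha\kappa/9,\qquad\Delta=R^{1-\beta}.$$

**Lemma 4.3.** *With overwhelming probability, the walks in $\Lambda_{2R}$ with at most $R^{2-\alpha}$ steps have total weight at most $e^\Delta$.*

**Proof:** Put $w=\lceil R^{1-\alpha/2}\rceil$ and $r=\lceil R^{\alpha/8}\rceil$. We work on the event of Lemma 4.2 for this $r$. By (2.1) and (4.1), we may also assume that for each direction and each pair of endpoints in $\Lambda_{4R}$,
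$$\log Z(\text{strict bridges with at most }2w^2\text{ steps})\le2w\log R.\tag{4.2}$$
All walks to be counted lie in $\Lambda_{2R}$ and have at most $w^2$ steps.

*Reduction to arches.* Call a walk *simple* if the column of each endpoint contains at most $w+1$ of its vertices, or if the same holds for rows. Given a walk, call a column *heavy* if it contains more than $w$ of its vertices. There are at most $w$ heavy columns.

Cut the walk at its first and last visits to non-heavy columns. The middle piece is simple. Each outer piece occupies at most $w+1$ columns, so it has at most $w+1$ vertices in any row, and is simple too. If every visited column is heavy, the whole walk is simple for the same reason. Thus it suffices to bound the total weight of simple walks, say those of column type, and then cube the bound.

If the endpoint columns of a simple walk differ, cut it at its last visit to the starting column and at its next visit to the final column. The middle piece is a strict bridge, which (4.2) controls. It remains to treat walks that start and end on a given column $H$ and have at most $w+1$ vertices there.

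Such a walk is determined by its start, its edges along $H$, and its systems of *arches* on the two sides of $H$. An arch is a piece with both endpoints on $H$ and all other vertices strictly on one side. The start and the edges along $H$ contribute a factor at most $e^{Cw\log R}$. The arches on one side are vertex-disjoint, and there are at most $w$ of them.

*Joining the arches.* Use coordinates in which $H$ is the vertical axis. Consider a system of $k$ arches on its right, with feet at heights $y_1<\dots<y_{2k}$. Put $y_0=-3R$ and $y_{2k+1}=3R$. Add abstract *caps* $\{y_{2i},y_{2i+1}\}$ for $0\le i\le k$. The arches and caps form a path from $y_0$ to $y_{2k+1}$, together with some cycles.

For $i=0,\dots,k-1$ in turn, compare the current cap $\{y_{2j},y_{2i+1}\}$ at $y_{2i+1}$ with the cap $\{y_{2i+2},y_{2i+3}\}$. If they lie in different components, replace them by the *inner* cap $\{y_{2i+1},y_{2i+2}\}$ and the cap $\{y_{2j},y_{2i+3}\}$. At least one of the two components is a cycle, so this operation merges them.

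At the end we have a single path from $y_0$ to $y_{2k+1}$. Inner caps join consecutive feet. The remaining, *outer*, caps occupy disjoint intervals of heights.

Realize an inner cap by going straight to the column $-r$, following a vertical $r$-corridor, and returning straight to $H$. For an outer cap, use the column $-3r$. These realizations are mutually disjoint. Adding a vertical edge at each end produces a strict vertical bridge from $(0,-3R-1)$ to $(0,3R+1)$. It has at most $w^2+C(wr+Rr)\le2w^2$ steps, and its part to the right of $H$ is the original system.

The corridors have total length at most $12R$. By Lemma 4.2, the added pieces have total weight at least $\exp(-C(Rr^{-\kappa}+wr^2))$, whatever the system. So (4.2) bounds the total weight of all systems by
$$\exp\big(2w\log R+C(Rr^{-\kappa}+wr^2)\big)\le\exp(CR^{1-\alpha\kappa/8}).$$
Combining the estimates bounds the weight in the lemma by $\exp(CR^{1-\alpha\kappa/8})$, which is at most $e^\Delta$ for large $R$. $\square$

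Taking $R=n$ in Lemma 4.3 and using Lemma 4.1 shows that $n^{-1}\log Z_n\to0$ almost surely. Thus $h_c$ is the quenched free energy, as stated in the Introduction.

For the rest of the section, assume that
$$R^{2-\beta/8}\le n\le R^2,\tag{4.3}$$
and put $m_0=R^{2-\beta/2}$. For $0\le m\le n$, define two free energies, with the convention $\log0=-\infty$:

- $F_m$ is $\log Z$ of the $m$-step walks from the origin in $\Lambda_{2R}$ that *end* in their own rightmost column.
- $S_m$ is $\log Z$ of the $m$-step walks in $\Lambda_R$, with any starting point, that *start* in their own rightmost column.

**Lemma 4.4.** *With probability at least $1-CR^{-\alpha}$, for every $m\in[m_0,n]$,*
$$F_{n-m}+S_m\le\log Z_n-cm/R .$$

**Proof:** Let $J=\lceil R^{7\alpha}\rceil$. For $1\le i\le J$, define $S_m^i$ like $S_m$, but in the box $(8R,3Ri)+\Lambda_R$ and with "leftmost" in place of "rightmost". These are independent copies of $S_m$.

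We work on the overwhelming event on which Lemma 4.3 holds in $\Lambda_{2R}$ and in these $J$ boxes, Lemma 4.2 holds with $\rho=1/10$, and $\log Z_n\ge-\sqrt n\log n$.

Let $\ell_0=\lfloor R^{2-\alpha}\rfloor$. Cutting a walk into pieces of at most $\ell_0$ steps shows that $F_m,S_m\le2R^\alpha\Delta$. Deleting its final steps shows that
$$S_{m+\ell}\le S_m+\Delta\qquad(0\le\ell\le\ell_0).\tag{4.4}$$
The same inequality holds in each of the $J$ boxes, and it remains true when the starting point is fixed.

Define the quantiles
$$q(m)=\sup\{x:\mathbb P(S_m\ge x)\ge R^{-3\alpha}\}.$$
For large $R$ they satisfy $q(m)\le2R^\alpha\Delta$.

*The box at the origin is not exceptional.* Divide $\{0,\dots,n\}$ into at most $2R^\alpha$ intervals of at most $\ell_0$ integers. For each interval and each integer $j$ with $|j|\le\lceil5R^\alpha\rceil$, let $\tilde m$ be the first element of the interval with $q(\tilde m)\le j\Delta$, if there is one. Each event $\{S_{\tilde m}>j\Delta\}$ has probability at most $R^{-3\alpha}$. So, with probability at least $1-CR^{-\alpha}$, none of these events occurs.

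Given $m$, take the least admissible $j$ with $q(m)\le j\Delta$. The corresponding $\tilde m$ is at most $m$, so (4.4) gives $S_m\le(j+1)\Delta$. Hence, for every $m$,
$$S_m\le q(m)+2\Delta\qquad\text{or}\qquad S_m\le-4R^\alpha\Delta.\tag{4.5}$$
In the second case,
$$F_{n-m}+S_m\le-2R^\alpha\Delta\le\log Z_n-R,$$
since $\alpha>\beta$ and $n\le R^2$. This is enough, because $m/R\le R$. We may therefore assume the first case, with $F_{n-m}$ and $S_m$ finite.

*Some other box is better.* For $m\ge m_0$, Lemma 3.1 gives $\mathbb P(S_m\ge q(m)+cm/R)\ge cR^{-6\alpha}$. Thus, with overwhelming probability, for every such $m$ there is $i\le J$ with
$$S_m^i\ge q(m)+cm/R.\tag{4.6}$$

*Travelling to it.* Choose the endpoint $z$ that contributes most to $F_{n-m}$, and the starting point $y$ that contributes most to $S_m^i$. Join them by three $r$-corridors, with $r=\lceil R^{1/10}\rceil$, along
$$z\to(5R,z_2)\to(5R,y_2)\to y .$$
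The joining walks are strict bridges. They therefore concatenate with every walk counted by $F_{n-m}$ that ends at $z$, and with every walk that starts at $y$ in its own leftmost column.

The corridors have total length at most $20RJ$. So the joining walks have at most $R^{3/2}\le\min\{\ell_0,m_0\}$ steps, and the logarithm of their total weight is at least
$$-CR^{1+7\alpha-\kappa/10}-6r^2\ge-\Delta.$$
Retain the number of steps $\ell$ that contributes most. By (4.4) in the $i$-th box, shortening the last walk from $m$ to $m-\ell$ steps loses at most $\Delta$. The concatenations then have exactly $n$ steps. The choices of $z$, $y$ and $\ell$ together lose at most $C\log R$. Hence
$$\log Z_n\ge F_{n-m}+S_m^i-3\Delta .$$
By (4.5) and (4.6), the right side is at least $F_{n-m}+S_m+cm/R-5\Delta$. Since $m/R\ge R^{1-\beta/2}\gg\Delta$, the lemma follows. $\square$

**Proof of Theorem 1.1:** Take $\delta=\beta/40$ and $R=\lfloor n^{1/2+\delta}\rfloor$. Then (4.3) holds for large $n$.

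Let $Z_n^R$ be the total weight of the $n$-step walks from the origin that stay in $\Lambda_R$. Cut each such walk at a visit to its rightmost column. The first part is counted by $F_{n-m}$, and its reversal is counted by $S_{n-m}$. The second part is counted by $S_m$. Therefore
$$Z_n^R\le\sum_{m=0}^n\exp\big(\min\{F_{n-m},S_{n-m}\}+S_m\big).\tag{4.7}$$
For $m\ge m_0$, Lemma 4.4 bounds the $m$-th term by $Z_n\exp(-cR^{1-\beta/2})$.

For $m<m_0$ we exchange the roles of the two parts. Let $F_m(x)$ be the translate of $F_m$ with starting point $x$. Reversing walks gives
$$S_m\le\log|\Lambda_R|+\max_{x\in\Lambda_R}F_m(x).$$
All the $F_m(x)$ have the same law. By (4.1), with overwhelming probability,
$$S_m\le F_m+3\sqrt{m_0}\log R\qquad\text{for all }m<m_0 .$$
Apply Lemma 4.4 with $n-m\ge n/2\ge m_0$ in place of $m$. This gives
$$S_{n-m}+S_m\le\log Z_n-\frac{cn}{2R}+3R^{1-\beta/4}\log R\le\log Z_n-cR^{1-\beta/8},$$
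where the last step uses (4.3).

Summing in (4.7), we find that, with probability at least $1-CR^{-\alpha}\ge1-n^{-\delta}$,
$$P_n^X(\gamma\subset\Lambda_R)=Z_n^R/Z_n\le(n+1)\exp(-cR^{1-\beta/2})\le\exp(-n^{1/3}).\qquad\square$$
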